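\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cro}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quasi-invariance for fractional KdV equations]{The sharp dispersion
threshold for the quasi-invariance of Gaussian measures under fractional KdV flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35R60, 60G30, 37K06}
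\keywords{Nonlocal dispersive equations, Gaussian measures, Quasi-invariance,
Modified energy}

\begin{abstract}
We study the transport of the Gaussian measure $\mu_s$ with covariance
$|D|^{-2s}$ by a class of periodic equations modelled on
$$\partial_tu-|D|^{\alpha}\partial_xu=\partial_x(u^2),\qquad 0<\alpha\le2 .$$
For every $s>4$, we prove that $\mu_s$ is quasi-invariant along the lifespan of
the solutions if and only if $\alpha>\frac12$. When $\alpha>\frac12$,
quasi-invariance holds for all real $s>\max\{2-\alpha,\frac{3-\alpha}2\}$. This
covers the Benjamin-Ono and Intermediate Long Wave equations for $s>1$, and the
KdV equation for $s>\frac12$. When $\alpha\le\frac12$, as for the Whitham
equation with surface tension, the solution belongs almost surely, at each time
$t\ne0$, to one explicit $\mu_s$-null set.

Quasi-invariance is derived from the fully symmetrised modified energy of
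Molinet, Pilod and Vento, whose quartic symbol vanishes on all Gaussian
pairings. Singularity is obtained by showing that the cubic part of this energy
appears in the covariance of the high frequencies, where it can be detected by a
law of large numbers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fractional KdV equations with Gaussian data}
This paper deals with the initial value problem
\begin{equation}\label{eq}
\begin{cases}
\partial_tu-i\omega(D)u=\partial_x(u^2),\\
u(0,\cdot)=\varphi,
\end{cases}
\end{equation}
on $\T=\R/2\pi\Z$. Here $D=-i\partial_x$, the unknown $u$ is real with mean zero,
and $\omega(\xi)$ behaves like $\xi|\xi|^\alpha$ at infinity. The choice
$\omega(\xi)=\xi|\xi|^\alpha$ gives the fractional KdV equation, which reduces to
the Korteweg-de Vries (KdV) equation for $\alpha=2$ and to the Benjamin-Ono (BO)
equation for $\alpha=1$.

The datum is distributed according to the law $\mu_s$ of the random series
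\begin{equation}\label{series}
\varphi=\sum_{n\ne0}\frac{g_n}{|n|^s}e^{inx},
\end{equation}
where $(g_n)_{n\ge1}$ are independent standard complex Gaussian variables,
$\E|g_n|^2=1$, and $g_{-n}=\overline{g_n}$. Almost surely, $\varphi\in H^\sigma$
for all $\sigma<s-\frac12$. The measure $\mu_s$ is called \emph{quasi-invariant}
if the law of $u(t)$ has the same null sets as $\mu_s$. In that case, every
almost sure property of \eqref{series} is inherited by the solution. Our purpose
is to determine how much dispersion is needed for this to happen.

\subsection{Review on the transport of Gaussian measures}
For integrable equations and special values of $s$, the conservation laws produce
invariant measures which have a density with respect to $\mu_s$. For KdV these
values are integers, see Bourgain \cite{Bo94} and Zhidkov \cite{Zh}. For BO they
are the positive multiples of $\frac12$, see the works of Deng, Tzvetkov and
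Visciglia \cite{De,TV,DTV}.

The study of quasi-invariance for Hamiltonian equations in the absence of such a
conservation law was started by Tzvetkov \cite{Tz}, for equations of BBM type.
The BBM regularisation of BO was later treated by Genovese, Luc\`a and Tzvetkov
\cite{GLT}. In these models the nonlinearity loses no derivative. Oh and Tzvetkov
\cite{OT}, and then Planchon, Tzvetkov and Visciglia \cite{PTV1}, used modified
energies to handle Schr\"odinger equations. The earlier result closest to ours is
\cite{PTV2}, where quasi-invariance is proved for the generalised KdV equations
and Gaussian measures of high integer order. The modified energies used there are
integrals of differential polynomials, a construction which is tied to local
dispersion and to integer values of $s$.

Some negative results are also known. Oh, Sosoe and Tzvetkov \cite{OST} showed
that quasi-invariance fails when the dispersion is removed from the cubic
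Schr\"odinger equation. This raises the question of the amount of dispersion
required, which was studied for fractional Schr\"odinger equations in
\cite{FTr,FTo}. For the cubic Szeg\H{o} equation, Coe and Tolomeo \cite{CT} found
a transition in the regularity: smooth Gaussian measures are quasi-invariant,
while rough ones become singular at almost every time.

For \eqref{eq} with $\alpha<2$, the nonlinearity loses a derivative and the
dispersion is nonlocal. To our knowledge, the quasi-invariance of $\mu_s$ for
large $s$ was open except at the levels of the conservation laws of the integrable
models. In particular, we know of no result for BO with $2s\notin\Z$, and of no
result, positive or negative, for large $s$ and $\alpha<1$.

\subsection{Statement of the results}
We work under the following assumption, with $0<\alpha\le2$.

\begin{hypothesis}\label{hyp}
The function $\omega\in C^1(\R)\cap C^\infty(\R\setminus\{0\})$ is real and odd.
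For some $\xi_0\ge1$ and all $j\ge0$, one has
$|\omega^{(j)}(\xi)|\lesssim_j\xi^{\alpha+1-j}$ on $[\xi_0,\infty)$. The reverse
inequality holds there for $j=0,1,2$, and also for $j=3$ if $\alpha<1$.
\end{hypothesis}

\begin{remark}
Besides $\xi|\xi|^\alpha$, this allows the symbol $\xi^2\coth\xi$ of the
Intermediate Long Wave (ILW) equation, with $\alpha=1$. It also allows the symbol
$\xi(\tanh\xi/\xi)^{1/2}(1+\varsigma\xi^2)^{1/2}$ of the Whitham equation with
surface tension $\varsigma>0$, with $\alpha=\frac12$. The lower bound for $j=3$
serves only to quote \cite{MPV}.
\end{remark}

Let $H^\sigma_0$ be the space of real $H^\sigma(\T)$ functions of mean zero, and
set
\begin{equation}\label{sigma}
\sigma_\alpha=\begin{cases}
1-\frac\alpha2&\text{for}\quad 1\le\alpha\le2;\\
\frac32-\alpha&\text{for}\quad \frac12<\alpha\le1;\\
\frac32&\text{for}\quad 0<\alpha\le\frac12.
\end{cases}
\end{equation}
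We use the following known fact. \emph{For $\sigma>\sigma_\alpha$, the problem
\eqref{eq} is locally well-posed in $H^\sigma_0$, with continuous dependence on
the data, and with uniqueness among all distributional solutions in
$C([0,T];H^\sigma_0)$.} For $\sigma>\frac32$ this is classical, see \cite{ABFS},
and the lifespan is then independent of $\sigma$. For $1\le\alpha\le2$ it is due
to Molinet and Vento \cite{MV}. For $\frac12<\alpha<1$ it is due to Molinet, Pilod
and Vento \cite{MPV}, who prove it in the larger range
$\sigma>\max\{\frac12,1-\frac{3\alpha}4,\frac32(1-\alpha)\}$.

Given $s>\sigma_\alpha+\frac12$, we fix $\sigma\in(\sigma_\alpha,s-\frac12)$ and
view $\mu_s$ as a measure on $H^\sigma_0$. Let $\cD_t$ be the open set of data
whose solution exists up to time $t$. The flow $\Phi_t$ is a homeomorphism from
$\cD_t$ onto $\cD_{-t}$, and we define the transported measure by
$$\mu_{s,t}=(\Phi_t)_\#(\one_{\cD_t}\mu_s).$$
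It is never zero, because $0\in\cD_t$ and $\mu_s$ has full support.

\begin{theorem}[Quasi-invariance]\label{th:qi}
Assume Hypothesis \ref{hyp} with $\frac12<\alpha\le2$, and let
$s>\max\{2-\alpha,\frac{3-\alpha}2\}$. For every $t\in\R$, the measures
$\mu_{s,t}$ and $\one_{\cD_{-t}}\mu_s$ are mutually absolutely continuous.
\end{theorem}

\begin{corollary}[Global flows]\label{coro}
The measures $(\Phi_t)_\#\mu_s$ and $\mu_s$ are mutually absolutely continuous
for all $t\in\R$ in each of the following cases:
\begin{itemize}
\item[(i)] Hypothesis \ref{hyp} holds with $\frac23<\alpha<1$, and $s>2-\alpha$;
\item[(ii)] the BO and ILW equations, with $s>1$;
\item[(iii)] the KdV equation, with $s>\frac12$.
\end{itemize}
\end{corollary}

To state the converse, fix $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$ and
$\chi\not\equiv0$, and put $\chi_N(\xi)=\chi(\xi/N)$. For $v=\sum v_ne^{inx}$, let
\begin{equation}\label{defA}
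A_N(v)=\sum_n\chi_N(n+\tfrac12)\,v_{n+1}\overline{v_n},\qquad
\gamma_N=\sum_n\frac{\chi_N(n+\frac12)}{\omega'(n+\frac12)}.
\end{equation}
We fix $N_0$ large, so that $|\gamma_N|\sim N^{1-\alpha}$ for $N\ge N_0$, and we
set $N_j=N_0^{4^j}$. Writing $u_1$ for the first Fourier coefficient of $u$, we
define the Borel set
\begin{equation}\label{defG}
\mathcal G=\Big\{u\ :\ \lim_{J\to\infty}\frac1J\sum_{j=1}^J
\frac{A_{N_j}(|D|^su)}{\gamma_{N_j}}=-2(2s+1)\,u_1\Big\}.
\end{equation}

\begin{theorem}[Singularity]\label{th:sing}
Assume Hypothesis \ref{hyp} with $0<\alpha\le\frac12$, and let $s>4$. Then
$\mu_s(\mathcal G)=0$, whereas $\mu_{s,t}$ is carried by $\mathcal G$ for every
$t\ne0$. In particular, $\mu_{s,t}$ and $\mu_s$ are mutually singular for every
$t\neq0$.
\end{theorem}

\begin{remark}
The two theorems decide the question for all $0<\alpha\le2$, all $s>4$ and all
times. Unlike in \cite{CT}, the singularity is not caused by roughness, since it
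occurs for arbitrarily large $s$. We do not claim that the conditions on $s$ are
optimal, and the remaining values of $s$ are left open.
\end{remark}

\subsection{Strategy of the proof}
Formally, $d\mu_s=e^{-E_2}du$ with $E_2=\frac12\sum|n|^{2s}|u_n|^2$. In their work
on low regularity well-posedness, Molinet, Pilod and Vento \cite{MPV} add to $E_2$
a cubic correction $E_3$, of the kind used in the $I$-method \cite{CKSTT}. They
symmetrise the quartic symbol $a_4$ of $\frac d{dt}(E_2+E_3)$ completely before
estimating it. We borrow this idea, and it helps in two ways. First, the lost
derivative falls on a low frequency. Second, $a_4$ vanishes whenever two
frequencies add up to zero. The second point removes the series
$\sum n^{-\alpha}|g_n|^2$, which diverges for $\alpha\le1$. What remains is
modelled on
$$\sum_{n\ge1}n^{-\alpha}g_{n+k}\overline{g_n},\qquad k\ne0,$$
and this series converges exactly when $\alpha>\frac12$.

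We deduce that $E_3$ and $\frac d{dt}(E_2+E_3)$ have all exponential moments on
balls of $H^\sigma$. An argument of Cruzeiro \cite{Cr} then bounds the densities
for a truncated flow, as long as this flow stays in a ball. In the spirit of
\cite{Bo94,FTo}, these bounds yield the compactness of the truncated solutions.
Their limit is identified by unconditional uniqueness.

For Theorem \ref{th:sing}, let $v=|D|^su$. Near the point $x$ and a large frequency
$\xi$, the density of $E_2+E_3$ is approximately
$\frac12\big(1+2(2s+1)u(x)/\omega'(\xi)\big)|v|^2$. One therefore expects the local
variance of $v(t)$ to be
\begin{equation}\label{heur}
1-2(2s+1)\frac{u(t,x)}{\omega'(\xi)},
\end{equation}
up to a term of size $|\xi|^{-\alpha}$ inherited from earlier times. We show that
the latter oscillates in $\xi$ and disappears after summation over $\xi\sim N$. The
correction in \eqref{heur} then gives $A_N$ a mean of size $N^{1-\alpha}$, while
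its fluctuations have size $N^{1/2}$. At $\alpha=\frac12$ the two are comparable,
which is the reason for the average over scales in \eqref{defG}.

\medskip
Section \ref{sec:2} contains the notation and the Gaussian estimates. The modified
energy is estimated in Section \ref{sec:3}, and \eqref{heur} is made precise in
Section \ref{sec:4}. Theorem \ref{th:qi} and Corollary \ref{coro} are proved in
Section \ref{sec:5}, and Theorem \ref{th:sing} in Section \ref{sec:6}. The bounds on
the symbols are proved in Appendix \ref{app}.

\section{Notation, function spaces and Gaussian estimates}\label{sec:2}

\subsection{Notation}
\begin{itemize}
\item We write $\cro\xi=1+|\xi|$ and $x_+=\max\{x,0\}$. Implicit constants may
depend on $\omega$, $s$, $\sigma$, the cutoff functions, the time interval and the
radius $R$ below. They never depend on $N$, $M$ or $p$.
\item The Fourier coefficients of $u$ are denoted by $u_n$. The sharp projections
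on $|n|\le L$, $|n|<L$ and $|n|>L$ are $\Pi_{\le L}$, $\Pi_{<L}$ and $\Pi_{>L}$.
\item $\Gamma_d$ is the set of $(n_1,\dots,n_d)\in(\Z\setminus\{0\})^d$ with sum
zero.
\item We write $\mu=\mu_s$ and regard $g_n=|n|^s\varphi_n$ as functions on
$(H^\sigma_0,\mu)$. The $\sigma$-algebra generated by $(g_n)_{|n|\le L}$ is
$\F_L$.
\end{itemize}

\subsection{Function spaces}
We use the norms
$$\|u\|_{H^r}^2=\sum_n\cro n^{2r}|u_n|^2,\qquad |u|_r=\sum_n\cro n^r|u_n|.$$
For $r\ge0$ we have $|uv|_r\le|u|_r|v|_r$, and $|u|_r\lesssim\|u\|_{H^{r'}}$ if
$r'>r+\frac12$. The open ball of radius $R$ in $H^\sigma_0$ is denoted by $B_R$.
For $t>0$, the set
$$\cD_{t,R}=\{\varphi\in\cD_t:\ \Phi_\tau\varphi\in B_R\ \text{for all }
\tau\in[0,t]\}$$
is open, and $\cD_t$ is the union of these sets over the integers $R$.

Operators are identified with their matrices in the basis $(e^{inx})$. We often use
Schur's test: if $|Y_{n,n'}|\le c_{n-n'}$, then $\|Y\|_{L^2\to L^2}\le\sum_kc_k$.

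The map $u(t,x)\mapsto u(-t,-x)$ preserves \eqref{eq}. The reflection in $x$
conjugates the Fourier coefficients, so it preserves $\mu$ and $\mathcal G$. It
will therefore be enough to consider positive times.

\subsection{Gaussian estimates}
Let $p\ge2$, and let $C_n$ be finitely many random variables such that $C_n$ is
$\F_{|n|-1}$-measurable. Then
\begin{equation}\label{bdg}
\Big\|\sum_nC_ng_n\Big\|_{L^p(\mu)}\lesssim\sqrt p\,
\Big\|\Big(\sum_n|C_n|^2\Big)^{1/2}\Big\|_{L^p(\mu)}.
\end{equation}
Indeed, if the $g_n$ are realised as increments of a complex Brownian motion, this
is the Burkholder-Davis-Gundy inequality for continuous martingales, whose constant
is $O(\sqrt p)$, see \cite{CK}.

\begin{lemma}\label{lem:double}
Let $c_{m,n}$, $0<|m|<|n|$, be finitely many bounded random variables such that
$c_{m,n}$ is $\F_{|m|-1}$-measurable. Then, for $p\ge2$,
$$\Big\|\sum_{m,n}c_{m,n}g_mg_n\Big\|_{L^p(\mu)}\lesssim
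p\,\Big(\sum_n\Big\|\sum_m|c_{m,n}|^2\Big\|_{L^\infty(\mu)}\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $C_n=\sum_mc_{m,n}g_m$. By \eqref{bdg} and Minkowski's inequality, the
left-hand side is $\lesssim\sqrt p\,(\sum_n\|C_n\|_{L^p}^2)^{1/2}$. We conclude by
applying \eqref{bdg} to each $C_n$.
\end{proof}

Three other standard facts will be used. The Gaussian tail bound gives
\begin{equation}\label{max}
\Big\|\max_{1\le n\le2M}|g_n|^2\Big\|_{L^p(\mu)}\lesssim p\log(2M).
\end{equation}
By Wick's formula, for a finite matrix $G$ indexed by nonzero integers,
\begin{equation}\label{wick}
\E\sum G_{n,n'}g_{n'}\overline{g_n}=\tr G,\qquad
\E\Big|\sum G_{n,n'}g_{n'}\overline{g_n}-\tr G\Big|^2\le2\|G\|_{HS}^2 .
\end{equation}
Finally, if $(X_j)$ is a sequence of martingale differences which is bounded in
$L^2$, then $J^{-1}\sum_{j\le J}X_j\to0$ almost surely.

\section{Energy estimates for the truncated flow}\label{sec:3}
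In this section $\frac12<\alpha\le2$ and $\sigma_\alpha<\sigma<s-\frac12$. Thus
$\sigma>0$ and
\begin{equation}\label{delta}
\delta:=\min\{\alpha-\tfrac12,\ \sigma+\alpha-\tfrac32,\ 2\sigma+\alpha-2\}>0.
\end{equation}
Let $\eta\in C_c^\infty((-2,2))$ be even, with $0\le\eta\le1$ and $\eta=1$ on
$[-1,1]$. For $N\ge1$ we set $S_N=\eta(D/N)$ and consider
\begin{equation}\label{trunc}
\partial_tu-i\omega(D)u=S_N\partial_x(S_Nu)^2 .
\end{equation}
The modes $|n|>2N$ evolve linearly. The other ones solve an ordinary differential
equation which conserves the $L^2$ norm. Hence \eqref{trunc} has a global flow
$\Phi^N_t$ on $H^\sigma_0$. The function $w=S_Nu$ satisfies
\begin{equation}\label{w}
\dot w_n=i\omega(n)w_n+i\lambda(n)(w^2)_n,\qquad\lambda(\xi)=\xi\,\eta(\xi/N)^2.
\end{equation}
Note that $\lambda$ is odd, and Lipschitz uniformly in $N$.

For $\xi_1+\xi_2+\xi_3=0$, let
$$a_3=\sum_{j=1}^3\xi_j|\xi_j|^{2s},\qquad\Omega=\sum_{j=1}^3\omega(\xi_j),\qquad
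b=\frac{a_3}{\Omega}\,\one_{\max|\xi_j|\ge n_*},$$
where $n_*$ is the constant in \eqref{res} below. We set $b=0$ if some $\xi_j$
vanishes, and we abbreviate $b(\xi_1,\xi_2)=b(\xi_1,\xi_2,-\xi_1-\xi_2)$. Following
\cite{MPV}, we define
$$E_2^N(u)=\frac12\sum_{|n|\le2N}|n|^{2s}|u_n|^2,\qquad
E_3^N(u)=\frac13\sum_{\Gamma_3}b(n_1,n_2)\,w_{n_1}w_{n_2}w_{n_3}.$$
Along \eqref{trunc}, symmetrisation gives
$\frac d{dt}E^N_2=-\frac i3\sum_{\Gamma_3}a_3w_{n_1}w_{n_2}w_{n_3}$. By \eqref{w},
$$\frac d{dt}E^N_3=\frac i3\sum_{\Gamma_3}b\,\Omega\prod_{j=1}^3w_{n_j}
-i\sum_{\Gamma_4}\lambda(n_1+n_2)b(n_1,n_2)\prod_{j=1}^4w_{n_j}.$$
After symmetrising the last sum, we obtain $\frac d{dt}(E_2^N+E_3^N)=Q^N(u)$, where
\begin{gather}
Q^N=-\frac i3\sum_{\Gamma_3,\ \max|n_j|<n_*}a_3\prod_{j=1}^3w_{n_j}
-\frac i6\sum_{\Gamma_4}a_4\prod_{j=1}^4w_{n_j},\label{defQ}\\
a_4=\sum_{1\le j<k\le4}\lambda(n_j+n_k)\,b(n_j,n_k).\label{defa4}
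\end{gather}

\begin{proposition}\label{prop:exp}
For all $R,\Lambda>0$,
$$\sup_N\int_{B_R}\exp\big(\Lambda|E_3^N|+\Lambda|Q^N|\big)\,d\mu<\infty.$$
\end{proposition}

\begin{proof}
The first sum in \eqref{defQ} is bounded on $B_R$. For a dyadic number $M\ge1$, let
$\mathcal J_M$ be the part of the second sum where $M\le\max|n_j|<2M$. Let
$\mathcal I_M$ be the corresponding part of $E_3^N$. We claim that, for $p\ge2$,
\begin{equation}\label{block}
\|\one_{B_R}\mathcal I_M\|_{L^p(\mu)}+\|\one_{B_R}\mathcal J_M\|_{L^p(\mu)}
\lesssim p\,M^{-\delta}\log^2(2M).
\end{equation}
This implies the proposition. Indeed, the blocks $M\le M_0$ are bounded on $B_R$
uniformly in $N$. The sum of the moduli of the other blocks has $L^p$ norm
$\lesssim pM_0^{-\delta/2}$. It remains to take $M_0$ large in terms of $\Lambda$
and to expand the exponential.

By symmetry we order the frequencies by increasing modulus. This only introduces
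bounded deterministic factors, as does the replacement of $w$ by $u$. The two
largest frequencies have size $\sim M$. We put $G_M=\max_{1\le n\le2M}|g_n|^2$ and
note that, if $u\in B_R$ and $K\ge1$,
\begin{equation}\label{l1}
\sum_{|n|\le2K}|u_n|\lesssim K^{(\frac12-\sigma)_+}\log(2K),\qquad
\sum_{K\le|n|<2K}|u_n|\lesssim K^{\frac12-\sigma}.
\end{equation}

By Lemma \ref{lem:a4}(i), only tuples with $n_j+n_k\ne0$ for all $j,k$ contribute
to $\mathcal J_M$. For these we have $|n_3|<|n_4|$, since $n_3=n_4$ would force
$n_1=n_2=-n_4$. Two regions remain.

\medskip\noindent
\textbf{Region A:} $|n_1|\le|n_2|<|n_3|<|n_4|$.
We multiply each term by the indicator function of
$\{\Pi_{<|n_3|}u\in B_R\}$, which changes nothing on $B_R$. The sum then takes the
form $\sum c_{n_3,n_4}g_{n_3}g_{n_4}$, where $c_{n_3,n_4}$ is
$\F_{|n_3|-1}$-measurable.

Given $u$, let $u^*=\Pi_{<m}u$, where $m\le2M$ is the largest integer for which this
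function belongs to $B_R$. The nonzero coefficients $c_{n_3,n_4}$ involve only modes
of $u^*$. Let $\theta=\min\{1,2\sigma\}$. Since $2\sigma<2s-1\le2s+1-\alpha$,
Lemma \ref{lem:a4}(ii) applies and gives
$$|c_{n_3,n_4}|\lesssim M^{1-\alpha-\theta}\,Y_{-n_3-n_4},\qquad
Y_k=\sum_{\substack{n_1+n_2=k\\|n_1|\le|n_2|}}|n_2|^\theta|u^*_{n_1}||u^*_{n_2}|.$$
We decompose $n_2$ dyadically. Young's inequality and \eqref{l1} yield
$$\|Y\|_{\ell^2}\lesssim\sum_{K\le M\text{ dyadic}}
K^{\theta-\sigma+(\frac12-\sigma)_+}\log(2K)\lesssim\log^2(2M)
\begin{cases}M^{(1-\sigma)_+}&\text{if }\sigma\ge\frac12,\\
M^{\frac12}&\text{if }\sigma<\frac12.\end{cases}$$
There are $O(M)$ values of $n_4$. By Lemma \ref{lem:double}, the $L^p$ norm of this
contribution is at most a constant times $p\log^2(2M)$, multiplied by
$M^{\frac12-\alpha+(1-\sigma)_+}$ if $\sigma\ge\frac12$ and by
$M^{2-\alpha-2\sigma}$ otherwise. Both powers are at most $M^{-\delta}$.

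\medskip\noindent
\textbf{Region B:} $n_2=n_3$.
The tuple is now determined by $(n_1,n_4)$, and
$|u_{n_2}u_{n_3}|\lesssim M^{-2s}G_M$. We use Lemma \ref{lem:a4}(ii) with
$\theta=0$, together with \eqref{l1}. On $B_R$, the contribution is bounded by
$$G_M\,M^{1-\alpha}M^{(\frac12-\sigma)_+}M^{\frac12-\sigma}\log(2M)
\le G_M\,M^{-\delta}\log(2M),$$
up to a constant. This is sufficient, by \eqref{max}.

\medskip\noindent
\textbf{The cubic term.}
On $\Gamma_3$ we have $|n_3|=|n_1|+|n_2|>|n_2|$, and $|b|\lesssim M^{2s-\alpha}$ by
Lemma \ref{lem:b}. If $|n_1|<|n_2|$, we insert the indicator function of
$\{\Pi_{<|n_2|}u\in B_R\}$ and argue as in Region A. Now
$|c_{n_2,n_3}|\lesssim M^{-\alpha}|u^*_{-n_2-n_3}|$, so Lemma \ref{lem:double} gives
the bound $pM^{\frac12-\alpha}$. If $n_1=n_2$, the tuple is determined by $n_3$, and
the sum is $O(G_MM^{\frac12-\alpha-\sigma})$ on $B_R$. This proves \eqref{block}.
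\end{proof}

\section{Covariance estimates for the linearised flow}\label{sec:4}
This section is deterministic. We assume $0<\alpha\le\frac12$, fix $t>0$ and set
$\kappa=2s+1$. Let $N$ be large. Let $U(\tau,x)$, $\tau\in[0,t]$, be real, of class
$C^2$ in $\tau$, with Fourier support in $0<|k|\le N^{1/2}$, and such that
\begin{equation}\label{hypU}
\sup_{[0,t]}\big(|U|_3+|U_\tau|_1+|U_{\tau\tau}|_0\big)\lesssim1 .
\end{equation}
Let $W(\tau,\tau')$ be the propagator of the linear equation
$\partial_\tau z=P_\kappa z$, where
$$P_\kappa=i\omega(D)+2U\partial_x+(1+\kappa)U_x.$$
The operator $P_0$ is skew-symmetric, so that $P_\kappa^*=-P_{-\kappa}$. Moreover,
\begin{equation}\label{Pmat}
(P_\kappa)_{n,n'}=i\omega(n)\one_{n=n'}+i(n+n'+\kappa l)U_l,\qquad l=n-n'.
\end{equation}
As $U$ is smooth in $x$, the propagator acts on every Sobolev space.

\begin{lemma}\label{lem:W}
For $|r|\le2$ and $\tau,\tau'\in[0,t]$, we have
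$\|W(\tau,\tau')\|_{H^r\to H^r}\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{Pmat}, the entries of $\cro D^rP_\kappa\cro D^{-r}-P_0$ are
$O(|l||U_l|)$ if $|l|\le|n'|/2$, and $O(\cro l^3|U_l|)$ otherwise. This operator is
thus bounded on $L^2$, and Gronwall's lemma concludes the proof.
\end{proof}

The operator $C(\tau)=W(\tau,0)W(\tau,0)^*$ is the covariance of the solution with
white noise data. The next result is the rigorous form of \eqref{heur}.

\begin{proposition}\label{prop:cov}
We have
$$\sum_n\chi_N(n+\tfrac12)\,C_{n+1,n}(t)
=-2\kappa\,\gamma_N\,U_1(t)+O(N^{1-2\alpha}\log N).$$
\end{proposition}

\begin{proof}
We label the entries of a matrix $Y$ by
$y_k(\xi)=Y_{\xi+\frac k2,\xi-\frac k2}$, where $k\in\Z$ and $\xi\in\Z+\frac k2$. In
this way a function $y(x,\xi)=\sum_ky_k(\xi)e^{ikx}$ on $\T\times\R$ defines a
matrix. The function $1$ gives the identity, and real functions give Hermitian
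matrices. By \eqref{Pmat}, the map $\cL_\kappa:Y\mapsto P_\kappa Y+YP_\kappa^*$ reads
\begin{equation}\label{Lk}
\begin{split}
(\cL_\kappa y)_k(\xi)={}&i\big[\omega(\xi+\tfrac k2)-\omega(\xi-\tfrac k2)\big]y_k(\xi)
+2i\xi\sum_{l+j=k}U_l\big[y_j(\xi-\tfrac l2)-y_j(\xi+\tfrac l2)\big]\\
&+i\sum_{l+j=k}(j+\kappa l)U_l\big[y_j(\xi-\tfrac l2)+y_j(\xi+\tfrac l2)\big].
\end{split}
\end{equation}
We have $\partial_\tau C=\cL_\kappa C$ and $C(0)=1$. On smooth functions we compare
$\cL_\kappa$ with
$$\cL^0_\kappa=(\omega'(\xi)+2U)\partial_x-2\xi U_x\partial_\xi+2\kappa U_x .$$
For this purpose, note that for all $k\in\Z$ and $\xi\in\R$,
\begin{equation}\label{taylor}
\big|\omega(\xi+\tfrac k2)-\omega(\xi-\tfrac k2)-k\omega'(\xi)\big|
\lesssim k^2\cro\xi^{\alpha-1}.
\end{equation}
This is Taylor's formula if $|\xi|\ge\max\{|k|,2\xi_0\}$. Otherwise, for $k\neq0$,
we have $\cro\xi\lesssim|k|$ and the left-hand side is $O(|k|^{1+\alpha})$.

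\medskip\noindent
\textbf{Step 1: the corrected covariance.}
Let $\beta\in C^\infty(\R)$ be real and equal to $-2\kappa/\omega'(\xi)$ for
$|\xi|\ge2\xi_0$. Then $|\beta^{(j)}|\lesssim\cro\xi^{-\alpha-j}$. The Hermitian
matrix $y=C-1-\beta U$ solves
\begin{equation}\label{eqy}
\partial_\tau y=\cL_\kappa y+F^0+F^1,\qquad y(0)=-\beta U(0),
\end{equation}
where
\begin{align*}
F^0&=-\beta U_\tau+2\big((1+\kappa)\beta-\xi\beta'\big)UU_x,\\
F^1&=(2\kappa+\omega'\beta)U_x+(\cL_\kappa-\cL_\kappa^0)(\beta U).
\end{align*}
For $l\in\Z$ we have
$$|\beta(\xi\pm\tfrac l2)-\beta(\xi)|\lesssim\frac{|l|}{\cro\xi},\qquad
|\xi|\,\big|\beta(\xi-\tfrac l2)-\beta(\xi+\tfrac l2)+l\beta'(\xi)\big|
\lesssim\frac{l^2}{\cro\xi}.$$
These bounds follow from Taylor's formula if $|l|\le|\xi|$, and from the boundedness
of $\beta$ and $\xi\beta'$ otherwise. The function $2\kappa+\omega'\beta$ has compact
support. Using also \eqref{taylor}, we obtain
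\begin{equation}\label{F1}
|F^1_k(\xi)|\lesssim\frac{c_k}{\cro\xi},\qquad
c_k=\cro k^2|U_k|+\sum_{l+j=k}\cro l^2\cro j|U_l||U_j|,
\end{equation}
and $\sum_k\cro kc_k\lesssim1$ by \eqref{hypU}.

Since $\cro{\xi+\frac k2}^\alpha\le\cro\xi^\alpha\cro k$, Schur's test shows that
$y(0)$, $F^0$ and $F^1$ are bounded from $L^2$ to $H^\alpha$. Duhamel's formula reads
$$y(\tau)=W(\tau,0)y(0)W(\tau,0)^*
+\int_0^\tau W(\tau,\tau')(F^0+F^1)(\tau')W(\tau,\tau')^*\,d\tau'.$$
By Lemma \ref{lem:W}, $y(\tau)$ is therefore bounded from $L^2$ to $H^\alpha$. Its
$(n,n')$ entry is $O(\cro n^{-\alpha})$, and also $O(\cro{n'}^{-\alpha})$ because $y$
is Hermitian. Hence
\begin{equation}\label{ybound}
|y_k(\tau,\xi)|\lesssim\cro\xi^{-\alpha}.
\end{equation}

\medskip\noindent
\textbf{Step 2: an approximate solution of the dual equation.}
Write $\partial_\tau-\cL^0_{-\kappa}=X+2\kappa U_x$, where
$X=\partial_\tau-(\omega'+2U)\partial_x+2\xi U_x\partial_\xi$. For $\xi\in[N,2N]$, set
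$$q=\frac{2\xi\omega''}{\omega'},\qquad\Theta=x+(\tau-t)(\omega'+qU).$$
The choice of $q$ cancels the terms of size $N^\alpha$ in $X\Theta$, and we find
$$X\Theta=(q-2)U+(\tau-t)\big(qU_\tau+2(\xi q'-q)UU_x\big).$$
The function $\psi=iX\Theta+2\kappa U_x$ therefore has mean zero in $x$, and so does
$h=\psi\chi_N+2\xi U_x\partial_\xi\chi_N$. We define
$$\zeta=\frac{\partial_x^{-1}h}{\omega'},\qquad m=e^{i\Theta}(\chi_N+\zeta),\qquad
\widetilde m=e^{i(t-\tau)\omega'}m .$$
These functions are smooth in $\xi$ and supported in $\xi\in[N,2N]$. By
\eqref{hypU} and the algebra property, we have for each $j\ge0$, uniformly in
$(\tau,\xi)$,
\begin{equation}\label{mbound}
\begin{gathered}
|\partial_\xi^j\zeta|_2\lesssim N^{-\alpha-j},\qquad|\zeta_\tau|_0\lesssim N^{-\alpha},\\
|\partial_\xi^j\widetilde m|_2\lesssim N^{-j},\qquad
|\partial_\xi^jm|_2\lesssim N^{j(\alpha-1)}.
\end{gathered}
\end{equation}
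Since $\omega'\zeta_x=h$, we get
$$(\partial_\tau-\cL^0_{-\kappa})m
=e^{i\Theta}\big(\zeta_\tau-2U\zeta_x+2\xi U_x\zeta_\xi+\psi\zeta\big),$$
and the norm $|\cdot|_0$ of this function is $O(N^{-\alpha})$.

The function $(\cL_{-\kappa}-\cL^0_{-\kappa})m$ is supported in $\xi\in[N/2,3N]$,
because $|l|\le N^{1/2}$ in \eqref{Lk}. We treat the first term of \eqref{Lk} with
\eqref{taylor}, and the other two with Taylor's formula in integral form. The
difference in the second term is centred, so its remainder is of third order. Thus
\begin{align*}
|(\cL_{-\kappa}-\cL^0_{-\kappa})m|_0
&\lesssim N^{\alpha-1}\sup_\xi|m|_2+N|U|_3\sup_\xi|\partial_\xi^3m|_0
+|U|_2\sup_\xi|\partial_\xi m|_1\\
&\lesssim N^{\alpha-1}+N^{3\alpha-2}.
\end{align*}
As $\alpha\le\frac12$, we conclude that
\begin{equation}\label{resid}
|(\partial_\tau-\cL_{-\kappa})m|_0\lesssim N^{-\alpha}\one_{[N/2,3N]}(\xi).
\end{equation}

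\medskip\noindent
\textbf{Step 3: duality.}
Let $(y,m)=\sum_k\sum_{\xi\in\Z+k/2}y_k(\xi)\overline{m_k(\xi)}$ be the
Hilbert-Schmidt pairing. Since $P_\kappa^*=-P_{-\kappa}$, we have
$(\cL_\kappa y,m)=-(y,\cL_{-\kappa}m)$. All sums converge absolutely, by
\eqref{ybound} and \eqref{mbound}. Hence \eqref{eqy} gives
\begin{equation}\label{dual}
(y,m)(t)=(y,m)(0)+\int_0^t\Big[(F^0,m)+(F^1,m)
+\big(y,(\partial_\tau-\cL_{-\kappa})m\big)\Big]d\tau .
\end{equation}
The last pairing is $O(N^{1-2\alpha})$ by \eqref{ybound} and \eqref{resid}. By
\eqref{F1}, $(F^1,m)=O(1)$.

Both $y(0)$ and $F^0$ are sums of terms $f(\xi)V(\tau,x)$, with $|V|_0\lesssim1$ and
$|f|+N|f'|\lesssim N^{-\alpha}$ on $[N,2N]$. For such a term,
$$(fV,m)=\sum_kV_k\sum_{\xi\in\Z+k/2}e^{i(t-\tau)\omega'(\xi)}\Psi_k(\xi),\qquad
\Psi_k=f\,\overline{\widetilde m_k}.$$
Here $\Psi_k$ is supported in $[N,2N]$, and $|\Psi_k|+N|\Psi_k'|\lesssim N^{-\alpha}$
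uniformly in $k$. The derivative of the summand is $O(N^{-1})$, so the inner sum
differs from the corresponding integral by $O(1)$. The integral is
$O(N^{1-\alpha})$. Since $|\omega''|\sim N^{\alpha-1}$ and
$|\omega'''|\lesssim N^{\alpha-2}$, one integration by parts shows that it is also
$O(N^{1-2\alpha}/(t-\tau))$. Therefore
$$|(fV,m)(\tau)|\lesssim1+\min\Big\{N^{1-\alpha},\frac{N^{1-2\alpha}}{t-\tau}\Big\}.$$
Because $t>0$ is fixed, \eqref{dual} yields $(y,m)(t)=O(N^{1-2\alpha}\log N)$.

Finally, $m(t)=e^{ix}(\chi_N+\zeta)$, and $\zeta$ contributes $O(N^{1-2\alpha})$ to
the pairing. The proposition follows, since
$$(y(t),e^{ix}\chi_N)=\sum_n\chi_N(n+\tfrac12)C_{n+1,n}(t)+2\kappa\gamma_NU_1(t).$$
\end{proof}

\section{Proof of Theorem \ref{th:qi} and Corollary \ref{coro}}\label{sec:5}
We return to the setting of Section \ref{sec:3} and fix $T,R>0$. For
$0\le t\le T$, let
$$O^N_t=\{\varphi:\ \Phi^N_\tau\varphi\in B_R\ \text{for all }\tau\in[0,t]\}.$$

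\subsection{Density bounds}

\begin{lemma}\label{lem:dens}
For every Borel function $F\ge0$ and every $t\in[0,T]$,
\begin{equation}\label{dens}
\int_{O_t^N}F(\Phi^N_t\varphi)\,d\mu(\varphi)\lesssim\|F\|_{L^8(\mu)}.
\end{equation}
\end{lemma}

\begin{proof}
The flow $\Phi^N_t$ rotates the modes $|n|>2N$, and so preserves their law. On the
other modes it preserves the Lebesgue measure. Indeed, $u$ has mean zero, so
$\partial\dot u_n/\partial u_n=i\omega(n)$ and the vector field is divergence free.
Let $d\rho=e^{-E_3^N}d\mu$. A change of variables gives
$(\Phi_t^N)_\#\rho=f_t\rho$, where
$$f_t(\Phi^N_t\varphi)=\exp\int_0^tQ^N(\Phi^N_\tau\varphi)\,d\tau .$$
Let $\Sigma_t=\Phi_t^N(O_t^N)\subset B_R$ and
$I=\sup_{0\le t\le T}\int_{\Sigma_t}f_t^2\,d\rho$. This number is finite, since $Q^N$
and $E^N_3$ are bounded on $B_R$ for fixed $N$. As in \cite{Cr}, Jensen's inequality
and the inclusion $O^N_t\subset O^N_\tau$ for $\tau\le t$ give
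\begin{align*}
\int_{\Sigma_t}f_t^2\,d\rho&=\int_{O^N_t}f_t(\Phi^N_t\varphi)\,d\rho
\le\frac1t\int_0^t\int_{O^N_\tau}e^{T|Q^N(\Phi^N_\tau\varphi)|}\,d\rho\,d\tau\\
&=\frac1t\int_0^t\int_{\Sigma_\tau}e^{T|Q^N|}f_\tau\,d\rho\,d\tau
\le I^{1/2}\Big(\int_{B_R}e^{2T|Q^N|}d\rho\Big)^{1/2}.
\end{align*}
The final bound also holds at $t=0$. Hence $I\lesssim1$, by Proposition
\ref{prop:exp}. We now use the Cauchy-Schwarz inequality three times, together with
the same proposition:
$$\int_{O_t^N}F(\Phi^N_t\varphi)\,e^{E_3^N}d\rho
\lesssim\Big(\int_{\Sigma_t}F^2f_t\,d\rho\Big)^{1/2}
\lesssim\Big(\int_{B_R}F^4\,d\rho\Big)^{1/4}\lesssim\|F\|_{L^8(\mu)}.$$
The left-hand side is that of \eqref{dens}.
\end{proof}

\subsection{\emph{A priori} estimate}
Fix $\sigma<\sigma'<s-\frac12$. For $\varphi\in B_R$, write
$u^N(t)=\Phi^N_t\varphi$ and set
$$T_N=\sup\{t\le T:\varphi\in O^N_t\},\qquad
Z_N=\sup_{0\le t\le T_N}\|u^N(t)\|_{H^{\sigma'}}.$$

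\begin{lemma}\label{lem:Z}
We have $\int_{B_R}Z_N^2\,d\mu\lesssim1$.
\end{lemma}

\begin{proof}
Let $X_n(t)=|n|^s|u^N_n(t)|$. By \eqref{trunc}, this function is Lipschitz on
$[0,T_N]$, with constant at most $R^2|n|^{s+1}$. Thus, for $p\ge2$,
$$\sup_{t\le T_N}X_n^p\le X_n(0)^p
+pR^2|n|^{s+1}\int_0^T\one_{O^N_t}X_n(t)^{p-1}\,dt .$$
We integrate over $B_R$ and apply \eqref{dens} with $F=|g_n|^{p-1}$. By H\"older's
inequality, this gives
$\int_{B_R}\sup_{t\le T_N}X_n^2\,d\mu\le C_p|n|^{2(s+1)/p}$. We multiply by
$|n|^{2\sigma'-2s}$ and sum over $n$. The series converges if $p$ is large, because
$2\sigma'-2s<-1$.
\end{proof}

\subsection{Convergence of the truncated flow}

\begin{lemma}\label{lem:conv}
Let $\varphi\in\cD_{T,R}$, and let $N\to\infty$ along a sequence on which
$Z_N(\varphi)$ is bounded. Then $\varphi\in O^N_T$ for large $N$ in this sequence,
and $\Phi^N_T\varphi\to\Phi_T\varphi$ in $H^\sigma$.
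\end{lemma}

\begin{proof}
It suffices to show that every subsequence has a further subsequence with these
properties. The functions $t\mapsto u^N(\min\{t,T_N\})$ are bounded in $H^{\sigma'}$
and, by \eqref{trunc}, uniformly Lipschitz in $H^{-3}$. After an extraction, they
converge in $C([0,T];H^\sigma)$ to some $u$, and $T_N\to T_\infty$. Since
$\sigma>0$, we can pass to the limit in the nonlinearity, and $u$ solves \eqref{eq}
on $[0,T_\infty]$. By unconditional uniqueness, $u(t)=\Phi_t\varphi$ on this
interval. Hence $u^N(T_N)\to\Phi_{T_\infty}\varphi\in B_R$.

If $\varphi\notin O_T^N$, then $\|u^N(T_N)\|_{H^\sigma}=R$. This is therefore
impossible for large $N$. It follows that $T_N=T$ for large $N$, and the lemma is
proved.
\end{proof}

\subsection{Quasi-invariance}
Let $F\ge0$ be bounded and continuous on $H^\sigma_0$, and let $\Lambda>0$. By Lemma
\ref{lem:conv},
$$\one_{Z_N\le\Lambda}\,\big|\one_{O^N_T}F\circ\Phi^N_T-F\circ\Phi_T\big|
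\longrightarrow0\quad\text{pointwise on }\cD_{T,R}.$$
By Lemma \ref{lem:Z}, $\mu(B_R\cap\{Z_N>\Lambda\})\lesssim\Lambda^{-2}$. We use
\eqref{dens} and dominated convergence, letting $N\to\infty$ and then
$\Lambda\to\infty$. This gives
$$\int_{\cD_{T,R}}F(\Phi_T\varphi)\,d\mu\lesssim\|F\|_{L^8(\mu)}.$$
By monotone convergence, $\mu(\cD_{T,R}\cap\Phi_T^{-1}E)\lesssim\mu(E)^{1/8}$ for open
sets $E$. By outer regularity, the same bound holds for Borel sets. Since $R$ is
arbitrary, $\mu_{s,T}\ll\mu$. By the time reversal symmetry, $\mu_{s,t}\ll\mu$ for all
$t\in\R$.

The measure $\mu_{s,t}$ is carried by $\cD_{-t}$. Let $E\subset\cD_{-t}$ satisfy
$\mu_{s,t}(E)=0$. Then $E'=\Phi_{-t}E$ is $\mu$-null, and so
$\mu(E)=\mu_{s,-t}(E')=0$. This proves Theorem \ref{th:qi}.

Corollary \ref{coro} follows, because $\cD_t=H^\sigma_0$ in the cases listed there.
This is proved in \cite{MPV} for $\frac23<\alpha<1$ and $\sigma>1-\frac{3\alpha}4$.
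For $\sigma\ge0$, it is proved in \cite{Mo} for BO, in \cite{CLOP} for ILW, and in
\cite{Bo93} for KdV.

\section{Proof of Theorem \ref{th:sing}}\label{sec:6}
Let $0<\alpha\le\frac12$ and $s>4$. Then $|\gamma_N|\gtrsim N^{1/2}$.

\subsection{The set $\mathcal G$ is negligible}
Under $\mu$, the variables $\gamma_{N_j}^{-1}A_{N_j}(|D|^s\varphi)$ are independent.
By \eqref{wick}, they are centred and bounded in $L^2$. The limit in \eqref{defG} is
thus almost surely zero. Since $\varphi_1\neq0$ almost surely, $\mu(\mathcal G)=0$.

It remains to prove that $\Phi_t\varphi\in\mathcal G$ for almost every
$\varphi\in\cD_{t,R}$, where $t,R>0$ are fixed. The lifespan does not depend on
$\sigma>\frac32$, so we may choose
$$\varepsilon=\min\{\tfrac{s-4}7,\tfrac1{10}\},\qquad
\sigma=s-\tfrac12-\varepsilon\ge\tfrac72+6\varepsilon.$$

\subsection{Reduction to the linearised flow}
Let $N=N_j$ and $L=N^{1/2}$. For every $\varphi\in H_0^\sigma$, we define
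$$U(\tau)=\begin{cases}\Pi_{\le L}\Phi_\tau\Pi_{\le L}\varphi
&\text{if }\Pi_{\le L}\varphi\in\cD_{t,R},\\0&\text{otherwise.}\end{cases}$$
This function is $\F_L$-measurable. By \eqref{eq}, the functions $U$, $U_\tau$ and
$U_{\tau\tau}$ are bounded in $H^\sigma$, $H^{\sigma-\frac32}$ and $H^{\sigma-3}$
respectively. Hence \eqref{hypU} holds, uniformly in $\varphi$. Let $W$ be the
associated propagator. Let $\Pi$ be the projection on $L<|n|\le N^2$, and let $\Pi'$
be the projection on $N/2\le n\le3N$. We set
$$z=W(t,0)\,\Pi\,|D|^s\varphi .$$

\begin{lemma}\label{lem:lin}
Assume that $\varphi$ and $\Pi_{\le L}\varphi$ belong to $\cD_{t,R}$. Let
$u(\tau)=\Phi_\tau\varphi$ and $v=|D|^su$. Then
$$\sup_{[0,t]}|u-U|_0\lesssim N^{-\frac32-3\varepsilon},\qquad
|A_N(v(t))-A_N(z)|\lesssim N^{\frac12-\varepsilon}.$$
\end{lemma}

\begin{proof}
Let $\widetilde u(\tau)=\Phi_\tau\Pi_{\le L}\varphi$. Both solutions are bounded in
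$C^1$, so the $L^2$ estimate for their difference gives
$\|u-\widetilde u\|_{L^2}\lesssim L^{-\sigma}$. Therefore
$$|u-U|_0\le|\Pi_{\le L}(u-\widetilde u)|_0+|\Pi_{>L}u|_0
\lesssim L^{\frac12-\sigma}\le N^{-\frac32-3\varepsilon}.$$

Since $1+\kappa=2s+2$, we have $\partial_\tau v=P_\kappa v+r+r'$, with
\begin{align*}
r&=|D|^s\partial_x(u^2)-2uv_x-(2s+2)u_xv,\\
r'&=2(u-U)v_x+(2s+2)(u-U)_xv.
\end{align*}
Let $\nu(\xi)=\xi|\xi|^s$. After symmetrisation,
$$r_n=i\sum_{k+l=n}\big[\nu(k+l)-\nu(l)-k\nu'(l)-\nu(k)-l\nu'(k)\big]u_ku_l.$$
For $|k|\le|l|$, the bracket is $O(k^2|l|^{s-1})$. Hence
$\|r\|_{H^{1/2-\varepsilon}}\lesssim|u|_2\|u\|_{H^\sigma}\lesssim1$.

Next, $r'_n=i\sum_{k+l=n}(2l+(2s+2)k)|l|^s(u-U)_ku_l$. We split $r'=r^a+r^b$, where
$r^a$ contains the terms with $|k|>|l|/2$. For these terms,
$\cro n^{\frac12-\varepsilon}|k||l|^s\lesssim|k|^\sigma l^2$. For the other terms,
$|n|\sim|l|$. Young's inequality gives
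\begin{align*}
\|r^a\|_{H^{1/2-\varepsilon}}&\lesssim\|u-U\|_{H^\sigma}|u|_2\lesssim1,\\
\|r^b\|_{H^{-3/2-\varepsilon}}&\lesssim|u-U|_0\|u\|_{H^\sigma}
\lesssim N^{-\frac32-3\varepsilon}.
\end{align*}
Moreover, $v$ is bounded in $H^{-\frac12-\varepsilon}$, so that
$$\|\Pi_{\le L}v(0)\|_{H^1}\lesssim N^{\frac34+\frac\varepsilon2},\qquad
\|\Pi_{>N^2}v(0)\|_{H^{-2}}\lesssim N^{-3+2\varepsilon}.$$
By Lemma \ref{lem:W}, $\|\Pi'W\|_{H^\varrho\to L^2}\lesssim N^{-\varrho}$ for
$|\varrho|\le2$. Duhamel's formula thus yields
$$\|\Pi'(v(t)-z)\|_{L^2}\lesssim N^{-\frac14+\frac\varepsilon2}+N^{-1+2\varepsilon}
+N^{-\frac12+\varepsilon}+N^{-2\varepsilon}\lesssim N^{-2\varepsilon}.$$
The quadratic form $A_N$ is bounded on $L^2$ and involves only the modes selected by
$\Pi'$. As $\|\Pi'v(t)\|_{L^2}\lesssim N^{\frac12+\varepsilon}$, the second estimate
follows.
\end{proof}

\subsection{The law of large numbers}
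Let $\mathsf A$ be the matrix of the form $A_N$. Its only nonzero entries are
$\mathsf A_{n,n+1}=\chi_N(n+\frac12)$. Thus $\mathsf A=\Pi'\mathsf A\Pi'$ and
$\|\mathsf A\|_{HS}^2\lesssim N$. Write $W=W(t,0)$. This operator is
$\F_L$-measurable, whereas $\Pi|D|^s\varphi$ is independent of $\F_L$. We apply
\eqref{wick}, conditionally on $\F_L$, to the matrix $\Pi W^*\mathsf AW\Pi$. With
Lemma \ref{lem:W}, this shows that the variable
$$X_j=\gamma_N^{-1}\big(A_N(z)-\tr(\mathsf AW\Pi W^*)\big)$$
satisfies $\E[X_j\,|\,\F_L]=0$ and $\E|X_j|^2\lesssim N\gamma_N^{-2}\lesssim1$.
Furthermore, $X_j$ is $\F_{N_j^2}$-measurable and $N_j^2=N_{j+1}^{1/2}$. So the
$X_j$ are martingale differences, and
\begin{equation}\label{lln}
\frac1J\sum_{j=1}^JX_j\longrightarrow0\quad\text{almost surely.}
\end{equation}

Lemma \ref{lem:W}, with $r=1$ for the low modes and $r=-1$ for the high ones, gives
$\|\Pi'W(1-\Pi)\|_{L^2\to L^2}\lesssim N^{-1/2}$. This operator has rank $O(N)$.
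Hence
$$|\tr(\mathsf AW(1-\Pi)W^*)|\lesssim\|\Pi'W(1-\Pi)\|_{HS}^2\lesssim1 .$$
Since $\tr(\mathsf AWW^*)$ is the sum computed in Proposition \ref{prop:cov}, we obtain
\begin{equation}\label{mean}
\gamma_N^{-1}\tr(\mathsf AW\Pi W^*)=-2\kappa U_1(t)+O(N^{-\alpha}\log N).
\end{equation}

Now let $\varphi\in\cD_{t,R}$ satisfy \eqref{lln}. The set $\cD_{t,R}$ is open, so it
contains $\Pi_{\le L}\varphi$ for all large $j$. By Lemma \ref{lem:lin} and
\eqref{mean},
$$\frac{A_{N_j}(|D|^su(t))}{\gamma_{N_j}}=X_j-2(2s+1)u_1(t)+o(1)
\quad\text{as }j\to\infty .$$
Averaging over $j$ shows that $u(t)\in\mathcal G$. This proves Theorem
\ref{th:sing}.

\appendix
\section{Symbol estimates}\label{app}

\subsection{Estimates for $b$}
By \cite[Lemma 2.1]{MV}, there is $n_*\ge\xi_0$ such that
\begin{equation}\label{res}
|\Omega(\xi_1,\xi_2,\xi_3)|\sim\min_j|\xi_j|\,\max_j|\xi_j|^\alpha
\end{equation}
whenever $\xi_1+\xi_2+\xi_3=0$ and $\max_j|\xi_j|\ge n_*$. The symbol $b$ is real,
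even, and symmetric in its three arguments.

\begin{lemma}\label{lem:b}
We have $|b|\lesssim(\max_j|\xi_j|)^{2s-\alpha}$. If $|\xi|\ge2n_*$ and
$0<|k|\le|\xi|/4$, then $|\partial_\xi b(k,\xi)|\lesssim|\xi|^{2s-\alpha-1}$.
\end{lemma}

\begin{proof}
The mean value theorem gives $|a_3|\lesssim\min_j|\xi_j|\max_j|\xi_j|^{2s}$. At the
point $(k,\xi,-k-\xi)$, it also gives $|\partial_\xi a_3|\lesssim|k||\xi|^{2s-1}$ and
$|\partial_\xi\Omega|=|\omega'(\xi)-\omega'(\xi+k)|\lesssim|k||\xi|^{\alpha-1}$. Both
claims now follow from \eqref{res}.
\end{proof}

\subsection{Estimates for $a_4$}
For $\lambda(\xi)=\xi$, the next lemma is a consequence of a sharper bound in
\cite[Appendix A]{MPV}. We include a proof because we need uniformity with respect to
the truncation.

\begin{lemma}\label{lem:a4}
Let $s>\frac12$, and let $(n_1,\dots,n_4)\in\Gamma_4$ satisfy
$|n_1|\le\dots\le|n_4|$.
\begin{itemize}
\item[(i)] If $n_j+n_k=0$ for some $j\neq k$, then $a_4=0$.
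\item[(ii)] If $0\le\theta\le\min\{1,2s+1-\alpha\}$, then
$|a_4|\lesssim|n_2|^\theta|n_4|^{2s+1-\alpha-\theta}$, uniformly in $N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The symbol $a_4$ is symmetric. It is also odd, because $\lambda$ is odd and $b$
is even. Under the assumption, $(-n_1,\dots,-n_4)$ is a permutation of
$(n_1,\dots,n_4)$. Hence $a_4=-a_4$.

(ii) Let $t_{jk}=\lambda(n_j+n_k)b(n_j,n_k)$ for $j<k$. By Lemma \ref{lem:b},
$|t_{jk}|\lesssim|n_k|^{2s+1-\alpha}$, and this exponent is positive. This settles
the case where $|n_4|\le100\max\{|n_2|,n_*\}$.

In the remaining case, $|n_3|\sim|n_4|$. The above bound is sufficient for $t_{12}$.
Since $|n_3+n_4|\le2|n_2|$, we have $|t_{34}|\lesssim|n_2||n_4|^{2s-\alpha}$. Next,
$n_1+n_4=-(n_2+n_3)$, so the symmetry of $b$ gives $b(n_1,n_4)=b(n_1,n_2+n_3)$.
Therefore
$$t_{13}+t_{14}=\lambda(n_1+n_3)\,b(n_1,n_3)-\lambda(n_2+n_3)\,b(n_1,n_2+n_3).$$
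By the Lipschitz bound on $\lambda$ and Lemma \ref{lem:b}, this is
$O(|n_2||n_4|^{2s-\alpha})$. Exchanging $n_1$ and $n_2$, we get the same bound for
$t_{23}+t_{24}$. Since $\theta\le1$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFS} L. Abdelouhab, J. L. Bona, M. Felland and J.-C. Saut,
\emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D 40 (1989).

\bibitem{Bo93} J. Bourgain, \emph{Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations II},
Geom. Funct. Anal. 3 (1993).

\bibitem{Bo94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and
invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem{CK} E. Carlen and P. Kr\'ee, \emph{$L^p$ estimates on iterated stochastic
integrals}, Ann. Probab. 19 (1991).

\bibitem{CLOP} A. Chapouto, G. Li, T. Oh and D. Pilod, \emph{Deep-water limit of the
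intermediate long wave equation in $L^2$}, Math. Res. Lett. 31 (2024).

\bibitem{CT} J. Coe and L. Tolomeo, \emph{Sharp quasi-invariance threshold for the
cubic Szeg\H{o} equation}, preprint (2024).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$},
J. Amer. Math. Soc. 16 (2003).

\bibitem{Cr} A. B. Cruzeiro, \emph{\'Equations diff\'erentielles sur l'espace de
Wiener et formules de Cameron-Martin non-lin\'eaires}, J. Funct. Anal. 54 (1983).

\bibitem{De} Y. Deng, \emph{Invariance of the Gibbs measure for the Benjamin-Ono
equation}, J. Eur. Math. Soc. 17 (2015).

\bibitem{DTV} Y. Deng, N. Tzvetkov and N. Visciglia, \emph{Invariant measures and long
time behaviour for the Benjamin-Ono equation III}, Comm. Math. Phys. 339 (2015).

\bibitem{FTo} J. Forlano and L. Tolomeo, \emph{Quasi-invariance of Gaussian measures of
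negative regularity for fractional nonlinear Schr\"odinger equations}, preprint (2022).

\bibitem{FTr} J. Forlano and W. J. Trenberth, \emph{On the transport of Gaussian
measures under the one-dimensional fractional nonlinear Schr\"odinger equations},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

\bibitem{GLT} G. Genovese, R. Luc\`a and N. Tzvetkov, \emph{Quasi-invariance of Gaussian
measures for the periodic Benjamin-Ono-BBM equation}, Stoch. Partial Differ. Equ.
Anal. Comput. 11 (2023).

\bibitem{Mo} L. Molinet, \emph{Global well-posedness in $L^2$ for the periodic
Benjamin-Ono equation}, Amer. J. Math. 130 (2008).

\bibitem{MPV} L. Molinet, D. Pilod and S. Vento, \emph{Low regularity well-posedness of
nonlocal dispersive perturbations of Burgers' equation}, arXiv:2506.17801.

\bibitem{MV} L. Molinet and S. Vento, \emph{Improvement of the energy method for
strongly nonresonant dispersive equations and applications}, Anal. PDE 8 (2015).

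\bibitem{OST} T. Oh, P. Sosoe and N. Tzvetkov, \emph{An optimal regularity result on the
quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger
equation}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{OT} T. Oh and N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for the cubic
fourth order nonlinear Schr\"odinger equation}, Probab. Theory Related Fields 169 (2017).

\bibitem{PTV1} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{Transport of Gaussian
measures by the flow of the nonlinear Schr\"odinger equation}, Math. Ann. 378 (2020).

\bibitem{PTV2} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{Modified energies for the
periodic generalized KdV equation and applications}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire 40 (2023).

\bibitem{Tz} N. Tzvetkov, \emph{Quasiinvariant Gaussian measures for one-dimensional
Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015).

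\bibitem{TV} N. Tzvetkov and N. Visciglia, \emph{Invariant measures and long time
behaviour for the Benjamin-Ono equation II}, J. Math. Pures Appl. 103 (2015).

\bibitem{Zh} P. E. Zhidkov, \emph{Korteweg-de Vries and nonlinear Schr\"odinger
equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.

\end{thebibliography}
\end{document}
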